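\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[letterpaper,margin=1.12in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\title[Smooth solutions of cubic NLS with unbounded norms]{Smooth solutions with unbounded Sobolev norms for the defocusing cubic Schr\"odinger equation on the square torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We construct a \(C^\infty\) solution of the defocusing cubic nonlinear
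Schr\"odinger equation on the square two-torus whose \(H^s\) norm tends
to infinity for every sufficiently large \(s\). Along a sequence of
times this norm exceeds \(t^{cs}\), with an absolute constant \(c>0\).
The datum can be taken in any \(C^\infty\) neighborhood of zero or of a
plane wave. This answers Bourgain's question on unbounded orbits for
smooth data, and shows that the conjectured subpolynomial upper bound
fails even for such data. Each transfer lifts energy through a long
ladder of Fourier modes. The ladder is kept slightly out of resonance,
so that it follows a slow pulse at its foot and is nearly empty when
the transfer begins. An arithmetic property of the Bogoliubov
frequencies confines the resonances of every order to the ladder, and
a small control cancels their effect there.
\end{abstract}
\maketitle

\section{Introduction}

We study the equation
\begin{equation}\label{eq:nls}
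 i\partial_tu=-\Delta u+|u|^2u,\qquad u(0)=u_0,
\end{equation}
on \(\T^2=(\R/2\pi\Z)^2\), with variables \((x,y)\), normalized measure
and \(\|u\|_{H^s}^2=\sum_k\bk k^{2s}|\widehat u(k)|^2\). The equation is
globally well posed in \(H^s\) for \(s\ge2\) \cite{BG}, so a smooth datum
gives a solution that is smooth at all times. Mass and energy control
its \(H^1\) norm. We show that its higher derivatives need not stay
bounded.

\begin{theorem}\label{thm:main}
There are absolute constants \(s_*<\infty\) and \(c_*>0\) with the
following property. Every neighborhood of zero in \(C^\infty(\T^2)\)
contains a datum \(u_0\) whose solution satisfies, for all \(s\ge s_*\),
\begin{equation}\label{eq:main}
 \lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty,\qquad
 \limsup_{t\to+\infty}\,t^{-c_*s}\|u(t)\|_{H^s}=\infty .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:plane}
Let \(d\ge2\), \(a\in\C\) and \(k\in\Z^d\). Every \(C^\infty(\T^d)\)
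neighborhood of the plane wave \(ae^{ik\cdot x}\) contains a datum for
which the defocusing cubic equation has a global smooth solution
satisfying \eqref{eq:main}.
\end{corollary}

The constant \(s_*\) produced by the proof is large, and the solution is
bounded in \(H^2\). We prove nothing about the growth of low norms for
smooth data.

Bourgain \cite{BourgainProblem} asked whether the Sobolev norms of a
solution of the periodic defocusing equation can be unbounded, and
conjectured that they are always \(O(t^\epsilon)\) for each
\(\epsilon>0\). Polynomial upper bounds were obtained in
\cite{BourgainGrowth,Staffilani}, and Planchon, Tzvetkov and Visciglia
\cite{PTV} proved \(\|u(t)\|_{H^s}\lesssim t^{s-1+\epsilon}\) on \(\T^2\)
for integer \(s\). Theorem~\ref{thm:main} shows that the exponent in
such a bound must grow linearly with \(s\), however regular the datum is.

Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found smooth
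solutions of \eqref{eq:nls} with arbitrarily large finite growth.
Guardia and Kaloshin \cite{GK} estimated the time needed, and finite
growth near one-dimensional tori was obtained in \cite{GHHMP}. In these
results the datum depends on the growth to be achieved. Unbounded orbits
were found for the resonant system by Hani \cite{Hani}, on
\(\R\times\T^2\) by Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV},
for the Szeg\H o equation by G\'erard and Grellier \cite{GG}, and for
the half-wave equation by Chen \cite{ChenHalf}.

The closest work, and our starting point, is the recent paper of Chen
\cite{Chen}. For each \(s>1\) it gives a datum in \(H^s(\T^2)\) for which
the \(H^s\) norm of the solution of \eqref{eq:nls} diverges. For
\(s>2\) it reaches the rate \(\exp(c\sqrt{\log t/\log\log t})\). The datum
depends on \(s\), and the construction gives no regularity beyond the
norm that grows. Each transfer there amplifies a packet that is already
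present at time zero, and the amplification does not exceed a power of
the initial frequency of that packet. For a smooth datum it has to
exceed every power.

Several ideas below come from \cite{Chen}. These are to drive right
triangles of frequencies by tuned harmonics of a solution independent of
\(y\), to end each transfer on another such solution, and to join the
transfers along strongly stable directions. We also use its expansion of
the normal frequencies and its formula for the Taylor coefficients of the
inverse Birkhoff map. The new parts are the mechanism of the transfer and
the treatment of resonances of arbitrarily high order.

\subsection{Strategy of the proof}

The sums of adjacent vertices of a square centered at the origin form a
square that is \(\sqrt2\) times larger. Repeating this gives a ladder of
right triangles in \(\Z^2\) with four points in each generation, a
relative of the model example in \cite{CKSTT}. We dilate the ladder by an
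integer \(R\). Since it involves no denominators, its top can exceed any
given power of \(R\).

Each triangle is driven by its own harmonic of a one-dimensional
solution, tuned near resonance but not at it. At the foot of the ladder,
four modes on the horizontal axis emit pairs of waves and slowly
reabsorb them. The ladder follows this pulse adiabatically, and its
generation \(n\) behaves roughly like the \(2^n\)th power of the pulse.
The upper generations are therefore negligible before the peak, full at
the peak, and negligible again afterwards. Only the last triangle is
exactly resonant. While the ladder is full it feeds a very high mode on
the axis, which keeps its amplitude forever.

To make the solution converge to a one-dimensional one, we solve for the
other modes backwards from infinity. A resonance of any order could then
leave a trace in the initial datum and limit its regularity. Outside the
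ladder we exclude all of them. The frequency of a high mode \(k\) contains
the Bogoliubov corrections \(|k|^{-2},|k|^{-4},\dots\), which were used
for stability in \cite{FGL}. On our ladder the denominators of these
numbers contain only the primes two and five, and this forces the output
of a resonance to belong to the ladder again (Lemma~\ref{lem:closure}).
Inside the ladder, resonances of high order remain and may leave small
free oscillations. We cancel them exactly by forcing one triangle near
the foot at suitable frequencies (Lemma~\ref{lem:control}).

Section~\ref{sec:ladder} describes the ladder and
Section~\ref{sec:torus} the one-dimensional solution that drives it.
Section~\ref{sec:transfer} constructs one transfer.
Section~\ref{sec:limit} places infinitely many on a single trajectory.

\smallskip
\noindent\emph{Conventions.}
Multiplication by \(e^{2it\|u\|_{L^2}^2}\) changes no norm, so we work with
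\begin{equation}\label{eq:gauged}
 i\partial_tu=-\Delta u+(|u|^2-2\|u\|_{L^2}^2)u ,
\end{equation}
whose flow is denoted by \(S_t\). A frequency \(k\) is \emph{axial} if
\(k_y=0\), and is then identified with \(k_x\). Otherwise it is
\emph{transverse}. We identify \(\Z^2\) with \(\Z[i]\). For \(R\) prime to
five put
\[
 \Gamma_R=\{k\in(2+i)\Z[i]:\ k_y\in R\Z\}.
\]
The axial part of this lattice is \(5\Z\). The space \(H^2_R\) of \(H^2\)
functions with spectrum in \(\Gamma_R\) is invariant under \(S_t\).

The large parameter of one transfer is \(M=2^{n_*}\), with \(n_*\) even.
We put
\begin{equation}\label{eq:scales}
 \Theta=M^{A_1},\qquad \eta=M^{-A_2},\qquad \eps=M^{-A},\qquad
 \gamma=\eps^{4/3},
\end{equation}
where \(1\ll A_1\ll A_2\ll A\) are absolute constants chosen in this
order. \emph{In a factor \(M^{\pm C}\) the exponent is absolute and does
not depend on \(A_1,A_2,A\).} Other constants may depend on everything
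fixed before \(M\to\infty\), including the regularity required of the
datum. This distinction is what makes \(s_*\) independent of that
regularity.

\section{Axial solutions and a ladder of right triangles}\label{sec:ladder}

\subsection{Axial solutions}

Solutions of \eqref{eq:gauged} independent of \(y\) are called axial. Let
\(h^m\) be the space of Fourier coefficients of \(H^m(\T)\), and
\(\mathcal F\) the Fourier transform. We use the following properties of
the Birkhoff map \(z=\Phi(V)\) and its inverse \(\Psi\). The normalization
and the covariance statement are those of \cite[\S2.1]{Chen}.
\begin{enumerate}
\item[(B1)] For every integer \(m\ge0\), \(\Phi:H^m\to h^m\) is a real
analytic symplectic diffeomorphism with \(D\Phi(0)=\mathcal F\). It
commutes with translations and phase rotations. With \(I_n=|z_n|^2\), the
axial flow is \(i\dot z_n=\omega_n(I)z_n\), where
\(\omega_n=n^2+\chi_n(I)\) \cite{GKbook}.
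\item[(B2)] The maps \(\Phi-\mathcal F:H^1\to h^2\) and
\(\Psi-\mathcal F^{-1}:h^1\to H^2\) are real analytic \cite{KST}.
\item[(B3)] The map \(I\mapsto\chi(I)+I\) is holomorphic from a ball about
zero in complex \(\ell^2\) into \(\ell^{3/2}\), and vanishes to second
order at zero. Its differential is compact on \(\ell^2\). See
\cite[Theorem~18.1, Corollary~18.2]{MolnarThesis} together with
\cite[Appendix~A]{Chen}.
\item[(B4)] For every integer \(m\ge1\), the norms \(\|\Phi(V)\|_{h^m}\)
and \(\|V\|_{H^m}\) are comparable on the unit ball of \(H^1\)
\cite[Theorem~1]{Molnar}.
\end{enumerate}
Fix a small open ball about zero in \(h^2\). We take it so small that
these maps have bounded holomorphic extensions, with
\(\|D\chi+\mathrm{Id}\|_{\ell^2\to\ell^2}\le1/10\), on the complex ball of
ten times the radius. An \emph{axial torus} is the image under \(\Psi\) of
a set \(\{z_n=\sqrt{I_n}e^{-i\phi_n}\}\) in the small ball, where \(I\) has
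finite support \(\mathcal S\subset5\Z\). By covariance its points are
\[
 V(\phi,x)=\sum_{l\in\Z^{\mathcal S},\ \sum l_n=1}
      v_l\,e^{-il\cdot\phi}e^{ih_lx},\qquad h_l=\sum_nnl_n .
\]
Put \(B=2(|V|^2-\|V\|_{L^2}^2)\). The linearized equation for a transverse
perturbation is \(i\partial_tw=(-\Delta+B)w+V^2\bar w\). Treat \(w\) and
\(\bar w\) as independent and seek them in the form
\(e^{ik\cdot(x,y)-i\int(|k|^2+\mathsf e)dt}(f,g)\). With
\(D_x=-i\partial_x\) and \(\partial_t=\omega\cdot\partial_\phi\), the
equations are
\begin{equation}\label{eq:wkb}
\begin{aligned}
 (2k_xD_x+D_x^2+B-i\partial_t-\mathsf e)f+V^2g&=0,\\
 (2|k|^2+2k_xD_x+D_x^2+B+i\partial_t+\mathsf e)g+\bar V^2f&=0 .
\end{aligned}
\end{equation}
The next lemma is a form of the expansion in \cite[\S7.7]{Chen}.

\begin{lemma}\label{lem:wkb}
Fix an integer \(L\). For large \(|k_x|\) there are \(f(\phi,x)\),
\(g(\phi,x)\) and \(\mathsf e(\phi)\), with
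\(f-1,g,\mathsf e=O(|k_x|^{-1})\), that solve \eqref{eq:wkb} up to
\(O(|k_x|^{-L})\) in \(H^2\). The constants depend only on a Sobolev norm
of the torus, of some order \(r(L)\). The average of
\(\operatorname{Re}\mathsf e\) over the torus is a finite sum
\[
 E_k(I)=\sum_{1\le j\le L}\ \sum_m c_{j,m}(I)\,k_x^{-j}(k_x/|k|)^{2m},
\]
where each \(c_{j,m}\) is the average of a fixed polynomial functional on
\(H^{r(L)}\). Moreover:
\begin{enumerate}
\item \(\chi_n(I)=E_n(I)+O(|n|^{-L})\) for large \(n\notin\mathcal S\).
\item If \(V\) is a constant of mass \(\mu\), then
\(E_k=\sum_{1\le i\le L/2}b_i\mu^{i+1}|k|^{-2i}\) with all \(b_i\ne0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Expand in powers of \(k_x^{-1}\), treating \(\theta=k_x^2/|k|^2\in(0,1]\)
as a parameter, and let \(f\) have spatial mean one. At order \(j\), the
mean of the first equation gives \(\mathsf e_j\) and the rest gives
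\(D_xf_{j+1}\). The second equation gives \(g_{j+2}\), with a factor
\(\theta\). Since \(B\) has mean zero, \(\mathsf e_0=0\). Time derivatives
are expressed by the axial equation. This proves the first assertions.

For (1), apply \(D\Phi(V)\) to the approximate solution with \(k=n\), take
the coordinate \(n\), and remove the phase. By (B2) the result is a
function \(c(\phi)=1+O(1/|n|)\). Since \(z_n=0\), variations of the mass
and of the frequencies do not enter its equation, which is
\(i\partial_tc=(\chi_n-\mathsf e)c+O(|n|^{-L})\). Divide by \(c\) and
average over \(\phi\). The term \(\partial_t\log c\) has mean zero.
In (2), the equations reduce to
\((2|k|^2+2\mu+\mathsf e)\mathsf e=-\mu^2\). Thus
\(\mathsf e=(|k|^4+2\mu|k|^2)^{1/2}-|k|^2-\mu\), and we expand the root.
\end{proof}

\subsection{The ladder}

For \(0\le n\le n_*\), \emph{generation} \(n\) consists of the four points
\(i^j(1+i)^n(2+i)\). The \emph{sites} are these points and the axial points
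\(\pm5\cdot2^j\), \(0\le j\le n_*/2\). A triangle \((p,q;r)\) is a triple of
sites with \(p\perp q\) and \(p+q=r\). We use four kinds.
\begin{itemize}
\item The four \emph{drains} are \(\pm((1,-2),(4,2);(5,0))\) and their
doubles. Their eight inputs are the \emph{pumps} and their four outputs
are the \emph{reservoirs}. All of generation two consists of pumps.
\item A site of generation at least three, other than the pumps
\(\pm(8,4)\), is a \emph{rung}. Each rung is the sum of two adjacent sites
of the previous generation. This defines its triangle.
\item The \emph{last triangle} is \(2^{n_*/2-1}((1,-2),(4,2);(5,0))\). Its
output is the \emph{target}.
\item The \emph{control triangle} is \(((2,6),(6,-2);(8,4))\).
\end{itemize}
The first three kinds are the \emph{main} triangles. The six remaining
sites of generations zero and one are called idle. To \(e=(p,q;r)\) we
attach the vector \(\mathbf r_e=\delta_p+\delta_q-\delta_r\) indexed by the
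sites. These vectors are linearly independent. Indeed, the drains and the
last triangle each have their own axial site. After removing them, remove
the triangles of the rungs from the top down to generation four. The site
\((8,4)\) then occurs only in the control triangle.

The frequency attached to a site \(v\) is
\[
 k_v=Rv+(\beta_v,0),\qquad \beta_v=30(1+v_y/v_x)\in\{45,-30,120,20,30\}.
\]
These frequencies belong to \(\Gamma_R\) and are called \emph{active}. The
purpose of the shift \(\beta_v\) is to keep resonances away from the
vertical axis. With the linear form \(\mathsf l(v)=30(v_x+v_y)\) we have
\begin{equation}\label{eq:square}
 |k_v|^2=R^2|v|^2+2R\,\mathsf l(v)+\beta_v^2 .
\end{equation}
Hence the lengths \(|k_v|\) are distinct for large \(R\). For a triangle,
\[
 k_p+k_q-k_r=(h,0),\qquad |k_p|^2+|k_q|^2-|k_r|^2=\nu ,
\]
where \(h=\beta_p+\beta_q-\beta_r\) and
\(\nu=\beta_p^2+\beta_q^2-\beta_r^2\). We call \((h,\nu)\) its \emph{key}.
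There are five keys, and all have \(h\in5\Z\) and \(\nu-h^2\in50\Z\).

\begin{lemma}\label{lem:closure}
Let \((n_a)\) be integers indexed by the sites, and let
\(v\in(2+i)\Z[i]\) with \(v_x\ne0\). Suppose that
\[
 \sum_a\frac{n_a}{|a|^2}=\frac1{|v|^2},\qquad
 \sum_a\frac{n_a}{|a|^6}=\frac1{|v|^6},\qquad
 \sum_a\frac{n_a\mathsf l(a)}{|a|^4}=\frac{\mathsf l(v)}{|v|^4}.
\]
Then \(v\) is a site.
\end{lemma}

\begin{proof}
By the first identity \(|v|^2\) divides \(25M\). If
\(|v|^2=5\cdot2^n\), then \(v\) belongs to generation \(n\). Otherwise,
up to a unit, \(v\) is \((2+i)^2(1+i)^n\) or \(5(1+i)^n\), with
\(n\le n_*\). In the first case \(5\nmid v_x+v_y\). Divide the third identity
by \(30\). Its right side then has \(5\)-adic valuation \(-4\), while every
term on the left has valuation at least \(-3\), a contradiction. In the
second case multiply the first two identities by \(25\) and \(25^3\) and
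reduce modulo five. Only axial sites contribute on the left, and the two
left sides agree because \(4^{-j}\equiv4^{-3j}\). Thus
\(2^{-n}\equiv2^{-3n}\) and \(n\) is even. Since \(v_x\ne0\), the point \(v\)
is an axial site.
\end{proof}

\begin{lemma}\label{lem:R}
Fix \(R_0\) prime to five, \(D\ge1\) and \(0<\alpha\le1/2\). For large
\(M\) there is a prime \(\mathfrak p\) such that
\(R=R_0\mathfrak p\in[M^\alpha,2M^\alpha]\) has the following property.
Let \(\sum|n_a|\le4D\), and put \(v=\sum n_aa\) and \(k=\sum n_ak_a\).
\begin{enumerate}
\item If \(v_x=0\ne v_y\), then
\(\bigl|\sum n_a|k_a|^2-R^2|v|^2\bigr|\ge R/2\).
\item If \(v\ne0\), \(|k|^2=\sum n_a|k_a|^2\) and \(k\) is not active, then
\(v_x\ne0\) and
\[
 \max_{i\in\{1,3\}}\Bigl|\sum n_a|k_a|^{-2i}-|k|^{-2i}\Bigr|\ge M^{-C}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
There are \((\log M)^{O(1)}\) vectors \((n_a)\). Put
\(\beta=\sum n_a\beta_a\). We discard the \((\log M)^{O(1)}\) primes that
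divide one of the nonzero integers \(\mathsf l(v)-v_x\beta\). By
\eqref{eq:square},
\[
 \sum n_a|k_a|^2-|k|^2=R\bigl(RX+2(\mathsf l(v)-v_x\beta)\bigr)+O(1)
\]
with an integer \(X\). This gives (1). In (2) it gives
\(\mathsf l(v)=v_x\beta\). Hence \(v_x\ne0\), and \(v\) is not a site,
since otherwise \(k=k_v\).

For \(i=1,3\) consider the rational functions
\(\sum n_a|a+(z\beta_a,0)|^{-2i}-|v+(z\beta,0)|^{-2i}\) of \(z=1/R\). By
Lemma~\ref{lem:closure}, one of their values at zero, or the derivative of
the first at zero, does not vanish. This number is rational with
denominator at most \(M^C\). Multiply the function by its denominators,
normalized to equal one at zero. We get a polynomial of degree
\(d=O(1)\) in \(M^\alpha z\in[1/2,1]\), with a coefficient of size at least
\(M^{-C}\). It is at least \(M^{-C-1}\) in modulus outside \(O(1)\)
intervals of total length \(O(M^{-1/d})\). There are
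\(\gtrsim M^\alpha/\log M\) admissible primes, so one of them avoids all
these intervals.
\end{proof}

From now on \(R\) is chosen in this way. Active frequencies are then
\(O(M)\).

\begin{lemma}\label{lem:split}
Let \(a\) be a site and let \(k,k'\in\Gamma_R\) be inactive, with
\(k+k'=k_a+(h,0)\) and \(|h|\le R^{1/4}\).
\begin{enumerate}
\item If \(|k_x|\le R^{1/4}\), then
\(\bigl||k|^2+|k'|^2-|k_a|^2\bigr|\ge R\).
\item If one of our triangles \((p,q;r)\) has \(k_p+k_q-k_r=(h,0)\), then
the multisets \(\{|k|,|k'|,|k_r|\}\) and \(\{|k_a|,|k_p|,|k_q|\}\) differ.
\end{enumerate}
\end{lemma}

\begin{proof}
Write \(k_y=Rj\) and \(k'_y=Rj'\). The expression in (1) equals
\(-2R(Rjj'+(k_x-h)a_x)+O(R^{1/2})\). If the integer in parentheses
vanishes, then \(\mathfrak p\) divides \(k_x-h\), so \(k_x=h\) and
\(jj'=0\). If \(j=0\), then \(k'=k_a\) is active. If \(j\ne0=j'\), then \(a\)
is transverse and \(k'=((k_a)_x,0)\) does not belong to \(5\Z\). Both cases
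are excluded.

Suppose that the multisets in (2) agree. Active lengths are distinct, so
\(a=r\). We may then assume that \(k+k'=k_p+k_q\), \(|k|=|k_p|\) and
\(|k'|=|k_q|\). As \(k\ne k_p\), it is the mirror image of \(k_p\) in the
line spanned by \(k_p+k_q\). If \(r\) is axial, this image is not in
\(\Gamma_R\), because \(5\nmid(k_p)_y\). Otherwise \(|p|=|q|\), so
\(k=k_q+O(1)\) and \(k_y=(k_q)_y\). The points \(k\) and \(k_q\) also have
the same signed distance to that line, which is not horizontal. Hence
\(k=k_q\), a contradiction.
\end{proof}

\section{An axial torus that drives the ladder}\label{sec:torus}

\subsection{Harmonics with a prescribed key}

A \emph{word} is a finitely supported \(\ell\in\{0,\pm1\}^{5\Z}\) with
\(\sum\ell_n=1\), and its \emph{letters} are the points of its support.
Analyticity of \(\Psi\) gives
\[
 v_\ell=c_\ell(I)\prod_{\ell_n\ne0}\sqrt{I_n},
\]
where \(c_\ell\) is holomorphic on a ball of \(\ell^1\) and is bounded in
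terms of the number of letters. Let \(P\) and \(P'\) be the sets of
positive and negative letters. Chen \cite[\S5.3 and \S7.5]{Chen} proved
that
\begin{equation}\label{eq:path}
 c_\ell(0)=(-\tfrac12)^{|P'|}\sum\ \prod_{j=1}^{|P'|}
       \frac1{(p_j-p'_j)(p_{j+1}-p'_j)},
\end{equation}
where the sum is over all orderings \((p_j)\) of \(P\) and \((p'_j)\) of
\(P'\). We use two consequences, computed in \cite[\S6.1]{Chen}. For
\(P=\{-1,3,4\}\) and \(P'=\{1,5\}\) the expression equals \(-1/9\). If a
positive letter \(a\) and a negative letter \(b\) are added, then \(a-b\)
times the new expression tends, as \(a,b\to z\), to the old expression
multiplied by \(\sum_n\ell_n/(z-n)\).

\begin{lemma}\label{lem:word}
Fix a key \((h,\nu)\) and \(m\ge2\). For every large \(K\in5\Z\) there is a
word \(\ell=\ell(K)\) with \(2^{m+1}+13\) letters, all satisfying
\(K\le|n|\le K^{O(1)}\), such that \(\ell_{K+5}=1\), \(\ell_K=-1\) and
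\[
 \sum n\ell_n=h,\qquad \sum n^2\ell_n=\nu,\qquad
 |c_\ell(0)|\ge K^{-O(1)},\qquad \ell\cdot\chi(I)=O(K^{-m}).
\]
The last bound is uniform for axial tori with a fixed finite support.
\end{lemma}

\begin{proof}
Take the positive letters \(h-T,h+3T,h+4T\) and the negative letters
\(h+T,h+5T\). They give the sums \(h\) and \(h^2\). A dipole at \(n\) is
\(\delta_{n+5}-\delta_n\). Add dipoles with signs \(+,-,-,+\) at
\[
 10T,\qquad 11T,\qquad 12T,\qquad 13T+(\nu-h^2)/10 .
\]
The sums become \(h\) and \(\nu\). For \(0\le j<2^m\) add a dipole at
\(K+jb\), whose sign is the coefficient of \(X^j\) in
\(\prod_{i<m}(1-X^{2^i})\). These signs annihilate polynomials of degree
less than \(m\), so the sums do not change.

The expression \eqref{eq:path} is now a rational function of \((b,K,T)\).
By homogeneity, dilating these three parameters amounts to letting every
dipole collapse. In this limit each dipole contributes the value at its
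position of the function \(\sum\pm(z-n)^{-1}\) of the first five letters.
That value is positive at \(10T,\dots,13T\), and nonzero at \(K+jb\) for
generic parameters. The rational function is therefore not zero. Fix a
large \(b\in5\Z\), and then \(m'\ge m\), so that it remains nonzero on
setting \(T=K^{m'}\). This gives the lower bound.

By Lemma~\ref{lem:wkb}(1), the thirteen letters of size \(T\) contribute
\(O(T^{-1})\) to \(\ell\cdot\chi\). Taylor expansion at \(K\) of the powers
of \(1/n\) in that lemma shows that the others contribute \(O(K^{-m})\).
\end{proof}

\subsection{The divisors}

Fix an integer \(\sigma\ge3\), and take \(\alpha=1/(2\sigma)\) in
Lemma~\ref{lem:R}. Choose \(L\ge200\) with \(R^{-L/4}\le\eps^3\). A
transverse frequency is \emph{steep} if \(|k_x|\le R^{1/4}\). Put
\[
 \Omega_k=\begin{cases}
 |k|^2+E_k(I)&\text{if }|k_x|>R^{1/4},\\
 |k|^2&\text{if \(k\) is steep},\\
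 \omega_k(I)&\text{for the remaining axial }k.
 \end{cases}
\]
Near a torus with support \(\mathcal S\) we use the canonical coordinates
\((\phi,J,y)\). Here \(J\) is the displacement of the actions on
\(\mathcal S\), and \(y=(y_k)_{k\in\Gamma_R\setminus\mathcal S}\) consists of
the other Birkhoff coordinates and the transverse Fourier coefficients.
We consider only monomials
\(e^{il\cdot\phi}J^{\mathbf j}y^{\mathbf m}\bar y^{\mathbf m'}\) that are
invariant under translations and phase rotations. The \emph{degree} of
such a monomial is \(2|\mathbf j|+|\mathbf m|+|\mathbf m'|\), and its
\emph{divisor} is
\[
 \mathfrak d=l\cdot\omega-\sum_k(\mathbf m_k-\mathbf m'_k)\Omega_k .
\]
It has \emph{type 0} or \emph{type 1} if it contains no inactive factor or
exactly one. It has \emph{type 2} if it is cubic, with one active factor
and with inactive part \(y_ky_{k'}\) or \(\bar y_k\bar y_{k'}\).

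Suppose that each triangle \(e\) in a list has been given a word
\(\ell_e\). We call \(l\) \emph{tuned} if \(l=\sum l_e\ell_e\) with integers
\(l_e\), and its \emph{weight} is then \(\sum|l_e|\). A monomial with tuned
\(l\) is \emph{balanced} if \(\mathbf m-\mathbf m'=\sum l_e\mathbf r_e\).

\begin{proposition}\label{prop:torus}
Fix a point \(V_0\) of an axial torus, \(\delta>0\), \(R_0\) and \(D\).
Let \(M\) be large and let \(R\) be given by Lemma~\ref{lem:R}. Take a list
of \(O(\log M)\) triangles \(e\), with repetitions allowed, and numbers
\(\lambda_e\in[\eps^2,\eps^{1/4}]\). There are an axial torus, with support
\(\mathcal S\subset[-M^{o(1)},M^{o(1)}]\) of cardinality \(O(\log M)\), and
words \(\ell_e\) with disjoint supports in \(\mathcal S\), such that the
following hold.
\begin{enumerate}
\item Its actions on \(\mathcal S\) are at least \(R^{-1/100}\). It is
bounded in \(H^{r(L)}\) and lies within \(\delta\) of the torus of \(V_0\)
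in \(H^\sigma\). The angles outside the words can be fixed so that all the
resulting points are within \(\delta\) of \(V_0\).
\item There are widths \(s_n\ge1\) such that \(\Psi\) is holomorphic and
bounded on a fixed \(h^2\) neighborhood of the complex torus
\(|\operatorname{Im}\phi_n|\le s_n\). With \(|l|_s=\sum s_n|l_n|\), one has
\(\sum_le^{-\varsigma|l|_s}=O(1)\) for each fixed \(\varsigma>0\), and
\[
 2|v_{\ell_e}|=(1+o(1))\lambda_e=M^{o(1)}e^{-|\ell_e|_s}.
\]
\item For \(e=(p,q;r)\), one has \(k_p+k_q-k_r=(h_{\ell_e},0)\) and
\begin{equation}\label{eq:tune}
 \ell_e\cdot\omega=\Omega_p+\Omega_q-\Omega_r .
\end{equation}
Arbitrary numbers of size \(O(\eps^{5/4})\) can be added to the right sides
by changing the actions by at most \(\eps\).
\item Consider a monomial of type 0, 1 or 2, of degree at most \(D\), with
\(|l|_s\le D\log M\). If it has a steep factor, then
\(|\mathfrak d|\ge R/4\). If \(l\) is not tuned, then
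\(|\mathfrak d|\ge R^{-1/20}\). If \(l\) is tuned, then
\(|\mathfrak d|\ge M^{-C_0}\), with an absolute \(C_0\), in each of these
cases: type 1; type 2 and weight one; type 0, not balanced, and degree
plus weight at most \(30\).
\end{enumerate}
\end{proposition}

We use Cartan's estimate \cite{Levin} in the following form. Let \(F\) be
holomorphic with \(|F|\le1\) on a fixed connected open subset of \(\C^d\)
that contains a compact real box. Suppose that \(|F|\ge e^{-\Lambda}\),
\(\Lambda\ge1\), at some point of a fixed compact subset. Then the part of
the box where \(|F|\le e^{-t\Lambda}\) has measure \(O(e^{-ct})\).

\begin{proof}
Let \(\mathcal E\) be the finite-dimensional space spanned by the functions
\(c_{j,m}\) of Lemma~\ref{lem:wkb}. Choose
\(\mathcal S_0=5\Z\cap[-L_0,L_0]\), with \(L_0\ge500D\), so that it contains
the support of \(V_0\) and no nonzero element of \(\mathcal E\) vanishes for
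all actions supported in \(\mathcal S_0\). Let \(\mathcal B\) be a small box
of positive actions on \(\mathcal S_0\), close to the actions of \(V_0\). By
analyticity no nonzero element of \(\mathcal E\) vanishes on \(\mathcal B\).
Put \(K=M^{1/\log\log\log M}\).

\emph{Tuned divisors.} Once \eqref{eq:tune} holds, a tuned divisor is a
signed sum of frequencies \(\Omega_k\). The list of these sums does not
depend on the words, since (2) bounds the weight by \(D\).

Monomials with a steep factor are treated at the end. For type 2,
Lemma~\ref{lem:split}(1) covers an axial factor with \(|k|\le R^{1/4}\). For
type 1 such a factor would have \(v=0\) in the notation of
Lemma~\ref{lem:R}. It would then lie in \(\mathcal S_0\), where there is no
variable \(y_k\). Every other tuned divisor is an integer plus a function
\(F=\sum\pm E_k\in\mathcal E\) of size \(o(1)\), and only those whose integer
vanishes matter. There are at most \(M^{O(1/\log\log M)}\) of them. For
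type 2 this is the divisor bound for lattice points on a circle.

We claim that \(\|F\|_{\mathcal E}\ge M^{-C}\) in the cases listed in (4).
By Lemma~\ref{lem:wkb}(2) it suffices to find \(i\le100\) with
\(|\sum\pm|k|^{-2i}|\ge M^{-C}\). For type 1 this is
Lemma~\ref{lem:R}(2). In the other two cases the sum has at most \(90\)
terms, and the lengths do not cancel. For type 0 this holds because active
lengths are distinct. For type 2 it is Lemma~\ref{lem:split}(2), since
phase invariance fixes the sign of the word. A Vandermonde determinant
gives a nonzero sum with \(i\le90\), and its denominator is at most \(M^C\).

Cartan's estimate now shows that, outside a subset of \(\mathcal B\) of
measure \(o(1)\), all these functions satisfy
\begin{equation}\label{eq:Flower}
 |F|\ge K^{-1/2}\|F\|_{\mathcal E}.
\end{equation}
The remaining steps move the torus by \(O(K^{-1})\) in \(h^{r(L)}\), and so
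preserve \eqref{eq:Flower} up to a factor two.

\emph{The words.} Take \(m\) large in Lemma~\ref{lem:word}. A \emph{bank}
is a family of words \(\ell(K')\) with disjoint supports and
\(K\le K'\le K+(\log M)^{30}\). For each key it contains twice as many words
as there are entries in the list. Take \((\log M)^{20}\) disjoint banks,
and let \(P_i\) be the projections on their letters. The operator
\(\mathsf T=D\chi+\mathrm{Id}\) is bounded from \(\ell^2\) to
\(\ell^{3/2}\). Testing it on sums with random signs gives
\(\sum_i\|P_i\mathsf TP_i\|^6=O(1)\). Averaging over \(\mathcal B\), we find a
bank with
\begin{equation}\label{eq:bank}
 \|P_i\mathsf TP_i\|\le(\log M)^{-2}
\end{equation}
outside a subset of \(\mathcal B\) of measure \(o(1)\).

In each word \(\ell(K')\) of this bank give the letter \(K'+5\) the action
\(\mathsf uK^{-m/2}\). Call the letter \(K'\) the \emph{pivot}. Leave the
other letters empty, and determine the actions of the pivots from the
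equations \(\ell\cdot\chi=0\). By compactness of \(\mathsf T\), the norms of
\(P_i\mathsf T\) and \(\mathsf TP_i\) tend to zero. Hence these equations
can be solved by contraction for all \(|\mathsf u|<3\) and all actions on
\(\mathcal S_0\) in a fixed complex ball about zero containing
\(\mathcal B\). Before the new actions are added, \(\ell\cdot\chi\) is
\(O(K^{-m})\) on \(\mathcal B\), and therefore \(O(K^{-c})\) on that ball by
Cartan's estimate. So the solution is \(o(1)\) in \(\ell^1\). For real
parameters satisfying \eqref{eq:bank} and \(1\le\mathsf u\le2\), every pivot
has the positive action \((\mathsf u+o(1))K^{-m/2}\).

On this family each \(c_\ell\) is a bounded holomorphic function of the
parameters, equal to \(c_\ell(0)\) at the origin. By Cartan's estimate,
\(|c_\ell|\ge K^{-O(1)}\) outside a subset of \(\mathcal B\times[1,2]\) of
relative measure \(10^{-3}\). By Markov's inequality we can fix parameters
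for which \eqref{eq:Flower} and \eqref{eq:bank} hold and at least half the
words of each key satisfy this lower bound. Choose the \(\ell_e\) among
these. The two occupied letters of an unused word stay in \(\mathcal S\),
with no constraint on their actions.

Give the empty letters of \(\ell_e\) a common action \(\rho_e^2\), chosen so
that \(2|v_{\ell_e}|=(1+o(1))\lambda_e\). Then
\(\rho_e^{2^{m+1}+11}=M^{o(1)}\lambda_e\), so
\(R^{-1/200}\le\rho_e^2\le M^{-c}\) if \(m\) is large. These actions are
smaller than every power of \(K^{-1}\) and do not affect the bounds already
obtained. Take \(s_n=1\) on \(\mathcal S_0\), \(s_n=\log K\) on the letters
\(K'\) and \(K'+5\), and \(e^{s_n}=\rho_e^{-1}|n|^{-3}\) on the other letters
of \(\ell_e\). This proves (1) and (2). The number of \(l\) with
\(|l|_s\le D\log M\) is \(M^{o(1)}\), and for each of them \(h_l\) and
\(l\cdot\omega\) are at most \(M^{o(1)}\).

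For \(|k_x|>R^{1/4}\), the function \(E_k\) and its gradient in the actions
are \(O(R^{-1/5})\). We can therefore solve \eqref{eq:tune}, and its
perturbations, for the pivots of the words \(\ell_e\). This proves (3).

\emph{The other divisors.} On the manifold \eqref{eq:tune}, the
frequencies of the occupied indices other than these pivots are local
coordinates. Let them vary in a cube of side \(R^{-1/50}\). All previous
conclusions persist. An untuned \(l\) is a tuned vector plus a nonzero
integer vector \(l'\) that vanishes on the pivots. The gradient of the
divisor then differs from \(l'\) by at most \(1/2\). Indeed the terms
\(E_k\) contribute \(o(1)\), and each of the at most two empty axial
frequencies contributes at most \(1/9+o(1)\). By the divisor bound, only
\(M^{o(1)}\) divisors come within one of zero. Each is smaller than
\(R^{-1/20}\) on a fraction at most \(M^{o(1)}R^{1/50-1/20}\) of the cube,
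so some point avoids them all.

Finally, a steep factor gives \(|\mathfrak d|\ge R/4\) by
Lemma~\ref{lem:R}(1) for type 1 and by Lemma~\ref{lem:split}(1) for
type 2. If all three factors of a type 2 monomial have the same sign, its
divisor is at least \(R^2\).
\end{proof}

\section{One transfer in the full equation}\label{sec:transfer}

We say that an axial torus is \emph{split at rate \(\gamma\)} in \(H^2_R\)
if the following holds. Near the torus there are continuous families of
equivalent norms and of decompositions \(H^2_R=E^s\oplus E^c\). At the points
of the torus, the differential of \(S_{1/\gamma}\) has off-diagonal blocks
of norm at most \(1/100\). Its block on \(E^s\) has norm at most
\(e^{-9/10}\), and its block on \(E^c\) has an inverse of norm at most
\(e^{1/10}\).

\begin{proposition}\label{prop:transfer}
Let \(V\) be a solution on an axial torus \(\mathcal T\). Fix an integer
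\(\sigma\ge3\), \(\delta>0\), and \(R_0\) prime to five. For every large
\(M\) there are a multiple \(R\) of \(R_0\) prime to five, a solution \(W\) in
\(H^2_R\), and a solution \(V'\) on an axial torus \(\mathcal T'\), such that:
\begin{enumerate}
\item \(\|W(0)-V(0)\|_{H^\sigma}<\delta\), and
\(\dist_{H^2}(W(t),\mathcal T)<\delta\) for \(t\ge0\).
\item \(\|W(t)-V'(t)\|_{H^2}\le e^{-\gamma t/2}\) for \(t\ge0\).
\item \(|\Phi(V')_n|\ge2\eps^2\) for some \(n\ge M^{1/2}\).
\item \(\mathcal T'\) is split at rate \(\gamma\) in \(H^2_R\).
\end{enumerate}
\end{proposition}

The proof occupies this section. Give each site \(a\) an amplitude
\(\varrho_a\). It is \(\eps\) for pumps, reservoirs and idle sites,
\(\eps\eta\) for rungs, and \(\eps\eta^2\) for the other axial sites. Number
the rungs \(i=1,2,\dots\) in order of generation, and let \(n(i)\) be the
generation of \(i\). Let \(Q\) be a large absolute constant. Put
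\(G_e^0=\Theta Q^{-i}\) for the triangle of rung \(i\), and \(G_e^0=1\) for
the drains and the last triangle.

The list in Proposition~\ref{prop:torus} contains each main triangle
\(e=(p,q;r)\) once, with
\[
 \lambda_e=\gamma G_e^0\,\frac{\varrho_r}{\varrho_p\varrho_q}.
\]
For each rung of generation at least ten it also contains three copies of
the control triangle, with \(\lambda_e=\gamma\). We apply that proposition
to \(V(0)\), with \(\delta/2\) in place of \(\delta\). The integer \(N\) below
will depend only on \(\sigma\), and \(D\) is large in terms of \(N\) and
\(\sigma\).

\subsection{The normal form}

Write \(\xi\) for the inactive part of \(y\), and \(y_\perp\) for its active
transverse part. Let \(\|\xi\|_*\) be the \(\ell^2\) norm with weight
\(1+\eps^2((|k_x|-\eps^{-1})_+^2+k_y^2)\). It is equivalent to
\(\|\xi\|_{\ell^2}+\eps^2\|\xi\|_{h^2}\). Let \(H_{\rm ax}\) be the
Hamiltonian of the axial equation, which is a function of the axial
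actions.

\begin{lemma}\label{lem:nf}
Fix \(N\ge20\). On the region \(|J|\le\eps^{9/5}\),
\(\|y\|_{h^2}\le\eps^{9/10}\) there is a symplectic change of variables
that commutes with translations and fixes axial fields. It is holomorphic
for \(|\operatorname{Im}\phi|\le1/4\), where it moves points by at most
\(\eps^{4/5}\). In the new variables the Hamiltonian of
\eqref{eq:gauged} is
\[
 H_{\rm ax}+\sum_{k_y\ne0}\widetilde\Omega_k|y_k|^2+Z+\mathcal R,
 \qquad\widetilde\Omega_k=\Omega_k+O(\eps^2),
\]
with the following properties.
\begin{enumerate}
\item \(Z\) is a sum of \((\log M)^{O(1)}\) tuned monomials of type 0, each
with at least two transverse factors. The coefficient of a monomial of
degree \(d\) is at most \(M^{Cd}\prod_e(M^C\lambda_e)^{|l_e|}\). The monomial
is balanced if its degree plus its weight is at most \(30\).
\item For \(e=(p,q;r)\), the coefficient \(g_e\) of
\(e^{i\ell_e\cdot\phi}y_{k_p}y_{k_q}\bar y_{k_r}\) has modulus
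\((1+o(1))\lambda_e\).
\item If \(\|\xi\|_*\le\eps^{10}\), then \(i\dot\xi=\mathsf L\xi+\mathsf E\).
The operator \(\mathsf L\) depends on the other variables. Along any
continuous path of those, its propagator has norm at most
\(\exp(\eps^{3/2}|t-t'|)\) for \(\|\cdot\|_*\). The term \(\mathsf E\) is
\(\eps^{3/2}\)-Lipschitz in \(\xi\), and is at most \(\eps^N|y_\perp|\) at
\(\xi=0\). In the other equations, \(\xi\) and \(\mathcal R\) contribute at
most \(\|\xi\|_*+\eps^N|y_\perp|\).
\end{enumerate}
These statements persist if the actions of the torus are changed by at
most \(\eps\), and \(g_e\) then changes by at most \(\eps^{1/2}\lambda_e\).
\end{lemma}

\begin{proof}
Apart from \(H_{\rm ax}\), every term of the Hamiltonian has at least two
transverse factors. All our generators have this property too. They are
used a bounded number of times, with a bound depending on \(N\) and
\(\sigma\). At each truncation we discard Fourier modes with \(|l|_s\) above
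a large multiple of \(\log M\). On half of the complex strip these
contribute \(O(\eps^{2N})\), and they go into \(\mathcal R\). If \(D\) is
large, all the modes retained satisfy \(|l|_s\le D\log M\).

\emph{The quadratic part.} Choose \(\varsigma>0\) with
\(\eps^{-2\varsigma}\le R^{1/20}\). In a quadratic Hamiltonian, the mode
\(l\) couples each \(k\) to a single \(k'\). We use the norm
\(\sum_le^{(1-\varsigma)|l|_s}\bk{h_l}^2\sup|\text{coefficients}|\). The
transverse potential \(\int B|w|^2+\operatorname{Re}(\bar V^2w^2)\) has norm
\(O(1)\).

With respect to \(\omega\cdot J+\sum|k|^2|y_k|^2\), the terms \(y_ky_{k'}\)
have divisors at least \(R^2\). The terms \(y_k\bar y_{k'}\) with \(k\ne k'\)
not both steep have divisors at least \(R^{1/4}\). Remove these two classes
by successive Lie transformations, each of which gains \(O(R^{-1/4})\). Up
to \(O(\eps^{2N})\), what remains is a Hermitian form \(H_{\rm st}\) in the
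steep variables, which preserves \(k_y\), and a diagonal form
\(\sum d_k(\phi)|y_k|^2\) in the other transverse variables. Since \(B\) has
spatial mean zero, \(d_k=O(R^{-1/4})\).

Take the new coordinate \(k\) of the approximate solution in
Lemma~\ref{lem:wkb}, and argue as in part (1) of that lemma. This shows
that the average of \(d_k\) is \(E_k+O(\eps^2)\). The untuned modes of \(d_k\)
are removed exactly by phase rotations of norm \(O(R^{-1/5})\).

Before these transformations, the coefficient in (2) is
\(2\overline{v_{\ell_e}}\). If \(r\) is axial, (B2) adds a term of norm
\(M^{o(1)}/R\). The transformations change the cubic coefficients by
\(M^{o(1)}R^{-1/5}\) in norm. By the choice of \(\varsigma\) and
Proposition~\ref{prop:torus}(2), the mode \(\ell_e\) changes by
\(o(\lambda_e)\).

Put \(C_1=C_0+20\). Reduce the widths on the support of each \(\ell_e\) so
that the weight of the mode \(\ell_e\) in the norm decreases by the factor
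\(M^{C_1}\). Since \(\lambda_e\le\eps^{1/4}\), the widths stay above
\(s_n/2\). By phase invariance a nonconstant tuned mode of \(d_k\) has weight
at least two. The sum of these modes therefore has new norm at most
\(M^{-2C_1}\). Remove by phase rotations those whose divisor is at least
\(M^{-C_0}\), and call the rest \(H_{\rm d}\).

\emph{Higher degrees.} Let \(H_0\) be the part of degree two with constant
frequencies. Call a monomial of type 0, 1 or 2 removable if its divisor is
at least \(M^{-C_0}\). For \(d=3,\dots,4N\) in turn, choose a generator of
degree \(d\), made of removable monomials, whose bracket with
\(H_0+H_{\rm st}+H_{\rm d}\) cancels the removable terms of degree \(d\).
This equation is solved up to \(O(\eps^{2N})\) by a finite Neumann series,
measured in the coefficients. Indeed, \(H_{\rm d}\) costs
\(M^{C_0-2C_1+o(1)}\) at each step. The bracket with \(H_{\rm st}\) produces
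removable terms only from monomials with a steep factor, and their
divisors are at least \(R/4\). The part of this bracket that comes from
the derivative in \(J\) has two inactive factors and degree at least four,
and we leave it in place.

We measure the Fourier coefficients of a polynomial by their size, and the
size of their gradient in \(h^2\), on the unit ball. We sum over \(l\) with
the new weights. In the variables \(\bk k^2y_k\), extracting the removable
monomials and solving the equation above costs at most
\(\Lambda=M^{C_0+6}\), whatever the degree. A Poisson bracket costs
\(M^{o(1)}\). By Proposition~\ref{prop:torus}(1), each power of \(J\) in the
original Hamiltonian costs at most \(R\).

Up to factors \(M^{o(1)}\), induction gives the bound \(\Lambda^{3d-8}\) for
the terms of degree \(d\) before they are treated. It gives
\(\Lambda^{3d-7}\) for the generator and for those terms afterwards. The
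induction closes because
\[
 (3d-7)+(3d'-7)=3(d+d'-2)-8 .
\]
Thus the flows are defined on a ball of radius \(\Lambda^{-4}\). On the
region in the statement, the Taylor remainder is negligible.

Let \(Z\) be the sum of the remaining monomials of type 0, apart from the
constant quadratic terms and \(H_{\rm ax}\). The norm bounds and
Proposition~\ref{prop:torus}(4) give (1). Since the widths were reduced,
the coefficients \(g_e\) have changed only through the tuned modes of
\(d_k\). The relative change is at most \(M^{C_0-C_1+10}\), which proves
(2). All operations are analytic in the actions on a ball of radius
\(M^{-C_0-1}\), which proves the last sentence of the lemma.

\emph{The inactive equation.} No term of type 1 is left outside the
remainder. Let \(\mathsf L\) consist of the constant frequencies,
\(H_{\rm st}\), \(H_{\rm d}\), and the cubic terms with one active factor and
inactive part \(y_k\bar y_{k'}\). It is self-adjoint on \(\ell^2\). The first
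three parts commute with the weight of \(\|\cdot\|_*\). The last part has
size at most \(\eps^{4/5}\) and shifts frequencies by \(O(M)\), while the
logarithm of the weight is \(O(\eps)\)-Lipschitz. This bounds the
propagator.

By phase invariance, a remaining term of type 2 has odd weight, hence
weight at least three. Its linear operator on \(\xi\) is at most
\(M^C\eps^{3/4+9/10}\). Terms of degree at least four give at most
\(M^C\eps^{9/5}\). These operators are symmetric and bounded on \(h^2\). By
duality and interpolation they have the same bound on \(\ell^2\), and
therefore for \(\|\cdot\|_*\). Terms of the vector field that are at least
quadratic in \(\xi\) cost \(M^C\eps^{-4}\|\xi\|_*^2\). This proves (3).
\end{proof}

\subsection{The finite system}

For a main triangle define
\(G_e=|g_e|\varrho_p\varrho_q/(\gamma\varrho_r)=(1+o(1))G^0_e\). Write
\(G_i\) for the triangle of rung \(i\), and \(i',i''\) for its inputs. A rung
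\(k\) is a \emph{child} of \(i\) if \(i\) is one of its inputs, and the other
input is then denoted by \(k/i\). Put
\[
 \Delta_i=G_i+\sum_{k\text{ child of }i}G_k .
\]
Thus \(M^{-C}\Theta\le\Delta_i\le\Theta\), and the sum is \(O(G_i/Q)\).

Our variables are \(X=(x,\mathsf j)\), where \(x\) is indexed by the sites and
\(\mathsf j\in\R^{\mathcal S}\). The transverse part of \(x\) is \(x_\perp\). The
slow time is \(\tau=\gamma t\). The vector field \(F_0\) is defined by
\begin{equation}\label{eq:model}
\begin{aligned}
 i\partial_\tau x_p&=-G_ex_r\bar x_q,\quad
 i\partial_\tau x_q=-G_ex_r\bar x_p,\quad
 i\partial_\tau x_r=-G_ex_px_q&&\text{for a drain},\\
 i\partial_\tau x_i&=\Delta_ix_i-G_ix_{i'}x_{i''}
   -\sum_{k\text{ child of }i}G_kx_k\bar x_{k/i}&&\text{for a rung},\\
 i\partial_\tau x_r&=-G_ex_px_q&&\text{for the last triangle},
\end{aligned}
\end{equation}
with all other variables constant. The system is triangular: the drains act
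on the rungs, and the rungs act on the target. Each drain has the solution
\begin{equation}\label{eq:pulse}
 x_p=x_q=\operatorname{sech}G_e(\tau-2),\qquad x_r=i\tanh G_e(\tau-2).
\end{equation}
For paths on \(\tau\ge0\) put
\(\|X\|=\sup_\tau(e^{\tau/2}|x_\perp|+|X|)\), using maximum norms.

\begin{lemma}\label{lem:slow}
When the pumps have the values \eqref{eq:pulse}, the equations of the rungs
have an equilibrium \(\mathcal X(\tau)\) with entries in \([0,1]\). All its
entries equal one at \(\tau=2\). The function \(\mathcal X\) and its first
two derivatives are at most \(M^Ce^{-\tau/2}\).

Let \(F_1\) be a polynomial vector field that commutes with vertical
translations and satisfies \(|F_1|\le\eta^{3/4}|x_\perp|\) on the complex
polydisc of radius three. There is a path \(X^*\), with \(|X^*|\le2\) and
\(\|X^*\|\le M^C\), such that
\[
 |\partial_\tau X^*-(F_0+F_1)(X^*)|\le\eps^2e^{-\tau/2}
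\]
and the following hold.
\begin{enumerate}
\item At \(\tau=0\), the axial variables other than the reservoirs vanish,
and \(|x_v^*|\le2\cdot2^{-|v_y|/4}\) for each rung \(v\).
\item The target converges to a value of modulus at least \(M^{-C}\).
\item Let \(X^\circ\) be the path obtained for \(F_1=0\). Then
\(\|X^*-X^\circ\|\le\eta^{2/3}\). The drains of \(X^\circ\) are
\eqref{eq:pulse}. Its rungs differ from \(\mathcal X\) by at most
\(M^C\Theta^{-1}e^{-\tau/2}\), and so do their first derivatives.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the variables other than the rungs slow, and denote them by
\(\mathsf s\). The equation of a rung is
\(i\partial_\tau x_i=\Delta_i(x_i-\mathsf N_i)\). Here \(\mathsf N_i\) is a convex
combination of \(x_{i'}x_{i''}\) and of the products \(x_k\bar x_{k/i}\), and
the latter have weights \(O(1/Q)\). Treat conjugate variables as independent.
Put \(\delta_0=10^{-2}3^{-n_*}\), and let \(\mathsf s\) range over the
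polydisc with radius \(1+\delta_0\) in the transverse variables and radius
two in the others.

If \(Q\) is large, \(\mathsf N\) maps the set
\(|x_i|\le1+3^{n(i)}\delta_0\) into the set
\(|x_i|\le1+0.7\cdot3^{n(i)}\delta_0\). It contracts by \(0.7\) in the norm
\(\max3^{-n(i)}|x_i|\). Its fixed point \(\mathcal X_0(\mathsf s)\) is
holomorphic, and each of its derivatives costs \(M^C\). For pumps in
\([0,1]\), the map preserves the cube with sides \([0,1]\). If all pumps
equal one, the fixed point is \((1,\dots,1)\), and if they vanish it is zero.
This proves the first paragraph.

We improve this slow manifold by the usual iteration
\cite{Neishtadt,MacKay}. Let \(F^{\rm sl}\) be the slow part of
\(F_0+F_1\) and \(F_1^{\rm r}\) the rung part of \(F_1\). Define
\(\mathcal X_{m+1}\) by
\[
 \mathcal X_{m+1}=\mathsf N(\mathcal X_{m+1},\mathsf s)
 +i\Delta^{-1}\bigl(D\mathcal X_m\,F^{\rm sl}-F_1^{\rm r}\bigr)
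       (\mathcal X_m,\mathsf s).
\]
On slightly smaller polydiscs each step gains a factor \(M^C/\Theta\). After
a bounded number of steps the graph is invariant up to \(\eps^3\). Each
\(\mathcal X_m\) commutes with vertical translations. In particular it
vanishes, as does the error, when the slow transverse variables vanish.

On this graph we solve the slow equations near \eqref{eq:pulse}. Let
\(\tau_1\) be a large absolute constant. For \(\tau\ge\tau_1\), a linearized
drain is a small integrable perturbation of a constant system with
exponents \(\pm G_e\) for the pumps and zero for the reservoir. Integrate its
stable part forward from zero at \(\tau_1\), integrate the rest backward from
infinity, and continue to \(\tau=0\). This gives a bounded right inverse for
the weight \(e^{\tau/2}\). Integrate the idle variables backward from
infinity, and the remaining slow variables forward from zero. The system is
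triangular up to terms \(M^C\eta^{3/4}\), so a contraction gives \(X^*\) and
(3).

At \(\tau=0\) the slow transverse variables are smaller than \(1/2\), and
their sites have \(|a_y|\le4\). By vertical covariance, the component \(v\) of
\(\mathcal X_m\) vanishes to order \(|v_y|/4\) in them. The Schwarz lemma
gives (1). It also shows that the inputs of the last triangle are
negligible away from \(\tau=2\), so the target stays in the polydisc. Up to
\(M^C/\Theta\), the modulus of its limit is
\(G_e\int\mathcal X_p\mathcal X_q\,d\tau\). The integrand is nonnegative,
equals one at \(\tau=2\), and has derivative at most \(M^C\). This gives (2).
\end{proof}

Let \((p,q;r)\) be the control triangle. Let \(\mathbf b(X)\) be the vector with
entries \(x_r\bar x_q\) at \(p\), \(x_r\bar x_p\) at \(q\), and zero elsewhere.
A rung is \emph{high} if its generation is at least ten. The next lemma
shows that forcing in the direction \(\mathbf b\) reaches every high rung at
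polynomial cost.

\begin{lemma}\label{lem:control}
There are real numbers \(|\nu_i|\le\Theta\), indexed by the high rungs and
depending only on \(F_0\), with the following property. For every continuous
\(f\) with \(|f|\le e^{-\tau/2}\) there are \(w_i\in\C\) and a solution of
\[
 \partial_\tau Y=DF_0(X^\circ)Y
     -i\sum_iw_ie^{-i\nu_i\tau}\mathbf b(X^\circ)+f
\]
such that \(Y(0)\) vanishes on the high rungs and on the axial sites other
than the reservoirs. The pair \((Y,w)\) is real linear in \(f\), and
\(\|Y\|+|w|\le\Theta^2\).
\end{lemma}

\begin{proof}
The slow variables are treated as in the preceding proof. The pumps then add
a forcing of size at most \(M^C\Theta e^{-\tau/2}\) to the rungs. We solve
for the rungs backward from infinity and must choose \(w\).

\emph{Eigenvectors.} At \(\mathcal X(\tau)\), the linearized equation of the
rungs is \(i\partial_\tau Y=\mathsf AY+\mathsf B\bar Y\). The matrices are real
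and symmetric, with diagonals \(\Delta\) and zero. Their off-diagonal entries
are nonpositive and lie in a band of bounded width. The entry \((i,k)\) is
\(O(\Delta_{\max(i,k)})\). Consider
\[
 \mathsf Av^++\mathsf Bv^-=\Lambda v^+,\qquad
 \mathsf Av^-+\mathsf Bv^+=-\Lambda v^- .
\]
Fix \(j\), put \(v_j^+=1\), and let \(\Lambda\in[\Delta_j/2,2\Delta_j]\). Divide
each of the other equations by its diagonal entry. The resulting system
contracts by \(O(Q^{-1/2})\) in the norm \(\max Q^{|i-j|/2}|v_i^\pm|\). The
equation for \(v_j^+\) then determines a real eigenvalue. After normalizing
so that \(|v^+|^2-|v^-|^2=1\) in \(\ell^2\), we have
\begin{equation}\label{eq:eigen}
 \Lambda_j=\Delta_j(1+O(Q^{-1/2})),\qquad
 |v_i^+-\delta_{ij}|+|v_i^-|\le CQ^{-(1+|i-j|)/2}.
\end{equation}
The numbers \(\pm\Lambda_j\) are thus simple and form the whole spectrum. Their
gaps are at least \(M^{-C}\Theta\), and the matrix of eigenvectors is within
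\(O(Q^{-1/2})\) of the identity.

\emph{The overlap with the control.} At \(\tau=2\) the vector \(\mathbf b\) of
the equilibrium is the indicator of two rungs of generation three. Solve
\((\mathsf A+\mathsf B)\mathsf p=\mathbf b\). This equation reads
\(\mathsf p=D\mathsf N\,\mathsf p+\Delta^{-1}\mathbf b\). The matrix
\(D\mathsf N\) has nonnegative entries and is a contraction in the weighted
norm used in Lemma~\ref{lem:slow}. Hence \(\mathsf p\ge0\) and
\[
 \mathsf p_i\ge0.9(\mathsf p_{i'}+\mathsf p_{i''}),
\]
where \(\mathsf p\) is taken to be zero on pumps.

Let \(\mathsf m_n\) be the maximum of \(\mathsf p\) over the generations up to
\(n\). Each rung of generation three or four has a descendant in generation
five through rungs. For \(n\ge5\), each rung of generation \(n+3\) descends
from all the rungs of generation \(n\), and the minimum over a generation
increases with \(n\). Therefore a high rung satisfies
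\(\mathsf p_j\ge c\,\mathsf m_{n(j)-3}\ge c/\Theta\). Conversely, the contraction
applied above generation \(n\ge3\) gives
\(\mathsf p_i\le C3^{n(i)-n}\mathsf m_n\) for \(n(i)>n\). It follows that
\(\mathsf p_i\le C3^{|i-j|}\mathsf p_j\) for all \(i\), with \(C\) independent of
\(Q\). By \eqref{eq:eigen}, for large \(Q\),
\begin{equation}\label{eq:overlap}
 \bk{v^++v^-,\mathbf b}=\Lambda_j\bk{v^+-v^-,\mathsf p}
 \ge\tfrac12\Lambda_j\mathsf p_j\ge M^{-C}.
\end{equation}

\emph{The response.} Write the linearization along \(X^\circ\) in the moving
basis of eigenvectors. By Lemma~\ref{lem:slow}(3) it is diagonal up to a
matrix that, with its derivative, is at most \(M^Ce^{-\tau/2}\). The system is
Hamiltonian, so the diagonal of this matrix only changes \(\Lambda_j\) to a
real function \(\widetilde\Lambda_j\). Dividing the other entries by the gaps
gives a change of variables \(\mathrm{Id}+O(M^C/\Theta)\), after which they are
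at most \(M^C\Theta^{-1}e^{-\tau/2}\). The propagator is therefore bounded.

The forcing \(-iwe^{-i\nu\tau}\mathbf b\) contributes to the coordinate \(j\)
at time zero the amount
\begin{gather*}
 iw\widehat\varphi_j^{\,+}(\nu)+i\bar w\widehat\varphi_j^{\,-}(-\nu)
       +O(M^C|w|/\Theta),\\
 \widehat\varphi_j^{\,\pm}(\nu)=\int_0^\infty
   e^{i\int_0^\tau\widetilde\Lambda_j-i\nu\tau}\bk{v^\pm,\mathbf b}\,d\tau .
\end{gather*}
For \(\nu\notin[\Delta_j/2,2\Delta_j]\), one integration by parts gives
\(|\widehat\varphi_j^{\,\pm}(\nu)|\le M^C/(\Theta+|\nu|)\). If \(j\) is high,
\eqref{eq:overlap} and Plancherel's theorem show that one of these two
functions has \(L^2\) norm at least \(M^{-C}\). That function is therefore at
least \(M^{-C}\Theta^{-1/2}\) at some point of \([\Delta_j/2,2\Delta_j]\). Take
this point for \(\nu_j\) or \(-\nu_j\), according to the sign.

These intervals are disjoint. Hence \(w_j\) acts on the coordinate \(j\) with
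strength at least \(M^{-C}\Theta^{-1/2}\), and on every other coordinate with
strength at most \(M^C\Theta^{-1}\). Since \(A_1\) is large and the eigenbasis
is close to the standard basis, the map from \(w\) to the high part of
\(Y(0)\) is invertible. Its inverse has norm at most \(M^C\Theta^{1/2}\). Thus
\(\|Y\|+|w|\le M^C\Theta^{3/2}\le\Theta^2\).
\end{proof}

\subsection{The exact solution}

Put \(\kappa_a=\Omega_{k_a}-\gamma\Delta_a\), with \(\Delta_a=0\) if \(a\) is not
a rung. Use Proposition~\ref{prop:torus}(3) to arrange that
\[
 \ell_e\cdot\omega=\kappa_p+\kappa_q-\kappa_r
\]
for the main triangles. For the three control words of the high rung \(i\),
arrange the same identity with \(\gamma\nu_i\) added on the right. We keep
\(F_0\) unchanged and apply Lemma~\ref{lem:nf} at the new actions. Write
\[
 y_{k_a}=\varrho_ax_ae^{-i\vartheta_a},\qquad J=\eps^2\eta^{-1}\mathsf j .
\]
For an axial site, \(\vartheta_a\) is the time integral of the frequency
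\(\omega_{k_a}\) evaluated at the current axial actions. The transverse phases
are chosen so that
\begin{equation}\label{eq:gauge}
 \vartheta_p+\vartheta_q-\vartheta_r=\ell_e\cdot\phi+\arg(-g_e)
\end{equation}
for every main triangle.

To solve \eqref{eq:gauge}, leave the phase of the pump \((4,2)\) free. Take
\(\vartheta_a=\kappa_at\) for the idle sites and for one pump in each other
drain. The drains determine the remaining pumps, and the rungs follow
recursively. The free phase enters the last triangle with a positive integer
coefficient, so that triangle determines it. Thus
\(\vartheta-\kappa t\) is an affine function of \(\phi-\omega t\) and of its own
axial entries, with slope at most \(M^C\).

We claim that, for \(|X|\le3\), \(\|X\|\le M^C\) and
\(\|\xi\|_*\le\eps^{10}e^{-\tau/2}\), the equations for \(X\) are
\begin{equation}\label{eq:exact}
 \partial_\tau X=F_0(X)+F_1(X)-i\sum_iw_ie^{-i\nu_i\tau}\mathbf b(X)+F_2,
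 \qquad |F_2|\le\eta\eps e^{-\tau/2}.
\end{equation}
Here \(F_1\) is as in Lemma~\ref{lem:slow}, and \(F_2\) depends on all the
variables. We check the terms in turn.

The derivatives in \(\tau\) of \(\phi-\omega t\) and \(\vartheta-\kappa t\) are at
most \(\eps^{1/2}\). The main cubic terms give \eqref{eq:model}, together with
the action of an output on an input of larger amplitude. The latter has
coefficient \(G_e(\varrho_r/\varrho_p)^2\le\Theta\eta^2\). The main cubic terms
also contribute \(M^{o(1)}\eta\) to the equation for \(\mathsf j\).

The other balanced monomials without control words are autonomous, by
\eqref{eq:gauge}. They have degree at least four or weight at least two, so
they contribute at most \(\eps^{1/8}|x_\perp|\). So do the changes in \(g_e\)
and the autonomous part of \(\widetilde\Omega_{k_a}-\dot\vartheta_a-\gamma\Delta_a\),
with \(H_{\rm ax}\) expanded to degree four. All these terms form \(F_1\).
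On the axis, the rotation generated by \(H_{\rm ax}\) is cancelled exactly by
the choice of \(\vartheta_a\).

Unbalanced monomials contribute \(O(\eps^3|x_\perp|)\). The cubic term of one
control word gives \(\eps(1+o(1))e^{i\psi-i\nu_i\tau}\mathbf b\) in the equation
for \(i\partial_\tau x\), up to a phase drift of at most \(M^C\eps^{1/2}\tau\).
Its effect on the pump and on \(\mathsf j\) is smaller by a factor \(\eta^2\).
The constant \(\psi\) can be prescribed through the initial angle of one letter
of the word. The sum \(w_i\) of three such terms takes every value with
\(|w_i|\le\eps/10\), and the three angles can be chosen as continuous functions
of \(w_i\).

The vectors \(\mathbf r_e\) of distinct triangles are independent, so a balanced
quadratic monomial with \(l\ne0\) contains at least two control words. Every
other balanced monomial with a control word has degree at least four, or
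degree three and weight at least two. These terms contribute at most
\(\eps^{9/8}|x_\perp|\). Together with Lemma~\ref{lem:nf}(3), this proves
\eqref{eq:exact}.

We now solve the whole system on \(\tau\ge0\). The unknowns are
\(Y=X-X^*\) with \(\|Y\|\le\eps\), the vector \(w\) with \(|w|\le\eps/10\), and
the drifts of \(\phi-\omega t\) and of the axial phases
\(\vartheta_a-\kappa_at\). The drifts start at zero and are
\(\eps^{1/2}\)-Lipschitz in \(\tau\). The vector \(w\) determines \(\phi(0)\), the
angles outside the words being fixed as in Proposition~\ref{prop:torus}(1).

Given these unknowns, solve the equation for \(\xi\) backward from infinity.
Since \(\eps^{3/2}\ll\gamma\), Lemma~\ref{lem:nf}(3) gives a contraction for
the weight \(e^{\tau/2}\), and
\begin{equation}\label{eq:xi}
 \|\xi(\tau)\|_*\le\eps^{N-2}e^{-\tau/2}.
\end{equation}
Write the equation for \(Y\) in the form of Lemma~\ref{lem:control}. By
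\eqref{eq:exact} and Lemma~\ref{lem:slow}, the forcing \(f\), evaluated at the
given unknowns, is at most \(\eta^{1/2}\eps e^{-\tau/2}\). That lemma returns
a new pair \((Y,w)\) of size at most \(\Theta^2\eta^{1/2}\eps\le\eps/10\). The new
drifts are obtained by integrating their equations.

This map preserves a closed convex set and is continuous for locally uniform
convergence. Its image is equicontinuous. The Schauder--Tychonoff theorem
gives a fixed point, and hence a solution \(W\) of \eqref{eq:gauged} in
\(H^2_R\).

The variables \(y_\perp\) and \(\xi\) decay like \(e^{-\tau/2}\). So do all the
terms by which the other equations differ from the axial flow. Hence \(W\)
converges at this rate to an axial solution \(V'\), whose support consists of
\(\mathcal S\) and active axial frequencies. This proves
Proposition~\ref{prop:transfer}(2). The target of \(V'\) has modulus at least
\(\eps\eta^2M^{-C}\ge2\eps^2\), which is (3). The second part of (1) follows
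from Proposition~\ref{prop:torus}(1).

For (4), use the norm \(|\delta\phi|+|\delta X|+\eps^{-1}\|\delta\xi\|_*\) on
tangent vectors, with a Euclidean norm on each pair of pumps. On
\(\mathcal T'\) the reservoirs have modulus \(1+o(1)\). Each drain therefore has
orthogonal stable and unstable planes, with exponents \(\mp(1+o(1))\) in slow
time. Let \(E^s\) be the sum of the four stable planes. Let \(E^c\) be the sum of
the unstable planes and all the other coordinate directions. By
\eqref{eq:exact} and Lemma~\ref{lem:nf}(3), these other directions evolve
isometrically, and the blocks decouple, up to \(o(1)\) in one unit of slow
time. This proves (4).

\subsection{Regularity of the initial datum}

It remains to estimate \(W(0)\) in \(H^\sigma\). We first show that exponential
convergence to a smooth solution implies smoothness. The proof adapts the
flux estimate in \cite[Proposition~7.2]{Chen} to a bounded weight.

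\begin{lemma}\label{lem:reg}
Let \(u,v\) be solutions with \(H^2\) norm at most one for \(t\ge0\). Suppose that
\(\|u(t)-v(t)\|_{L^2}\le C'e^{-bt}\), with \(0<b\le1\). Then, for \(\sigma\ge2\),
\[
 \|u(0)\|_{H^\sigma}\le
 C_\sigma\bigl(\|v(0)\|_{H^{\sigma+1}}+C'+b^{-2\sigma-3}\bigr).
\]
\end{lemma}

\begin{proof}
Put \(r=\sigma+1\), \(m(k)=\min(\bk k,N_1)^r\) and
\(E(t)=\sum m(k)^2|\widehat u(k,t)|^2\). The derivative of \(E\) is a quartic
sum over \(k_1-k_2+k_3-k_4=0\) with symbol \(\sum\pm m(k_j)^2\). Let
\(N_2\le N_1\). Terms with all \(\bk{k_j}\le N_2\) contribute \(O(N_2^{2r})\).

In any other term, let \(k,k',k''\) be the three largest frequencies, in
decreasing order. If \(k,k'\) have opposite signs in the sum, or if
\(|k''|\ge|k|/10\), the symbol is
\(O(m(k)m(k')\bk{k''}^{1/2}N_2^{-1/2})\). The \(H^2\) norm controls
\(\sum\bk k^{1/2}|\widehat u(k)|\), so these terms contribute
\(O(N_2^{-1/2}E)\). In the remaining terms \(|\sum\pm|k_j|^2|\gtrsim N_2^2\), and we
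integrate by parts in time. On \([0,t]\) this gives
\[
 \sup E-\inf E\le C(1+t)\bigl(N_2^{2r}+N_2^{-1/2}\sup E\bigr).
\]
Take \(N_2\) to be a large multiple of \((1+t)^2\). Then
\(\sup E\le2\inf E+C(1+t)^{4r+1}\). If this \(N_2\) exceeds \(N_1\), the bound is
trivial.

Apply this to \(u\) and to \(v\) with \(t=rb^{-1}\log N_1\). At that time their
weighted norms differ by at most \(C'\). Hence the \(L^2\) norm of the part of
\(u(0)\) with \(\bk k\ge N_1\) is at most
\[
 CN_1^{-r}\bigl(\|v(0)\|_{H^r}+C'+(b^{-1}\log N_1)^{2r+1}\bigr).
\]
Summing over dyadic \(N_1\) proves the lemma.
\end{proof}

The support of \(V'\) has size \(O(M)\). By (B4) and Lemma~\ref{lem:reg},
\(\|W(0)\|_{H^{\sigma+1}}\le\eps^{-10\sigma}\). The exponent does not depend on
\(N\).

In the normal form coordinates of \(W(0)\), replace \(\xi\) and the active
variables with \(|k|>R^{3/2}\) by zero. Let \(W^\flat\) be the corresponding field.
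Since \(Y(0)\) vanishes on the high rungs and on the high axial sites,
Lemma~\ref{lem:slow}(1) and \eqref{eq:xi} give
\[
 \|W(0)-W^\flat\|_{H^2}\le\eps^{N-5}.
\]
Let \(V^\flat\) be the point of the prepared torus with angles \(\phi(0)\). Complex
translations of size \(R^{-2}\) keep the truncated coordinates in the domain of
Lemma~\ref{lem:nf}. All our changes of variables commute with translations.
Hence \(W^\flat-V^\flat\) is analytic in a strip of width \(R^{-2}\), with \(H^2\)
norm \(O(\eps^{3/4})\) there. Its \(H^{\sigma+1}\) norm is therefore
\(O(\eps^{3/4}R^{2\sigma+2})=o(1)\).

Since \(\|V^\flat\|_{H^{\sigma+1}}\le M^{o(1)}\), interpolation gives
\(\|W(0)-W^\flat\|_{H^\sigma}=o(1)\) for \(N=20\sigma^2\). Finally
\(\|V^\flat-V(0)\|_{H^\sigma}\le\delta/2+o(1)\). This completes the proof of
Proposition~\ref{prop:transfer}.

\section{Infinitely many transfers on one trajectory}\label{sec:limit}

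\subsection{Restoring an earlier transfer}

For a solution \(V\) on an axial torus \(\mathcal T\), let
\(\mathcal N(V,R,\delta)\) be the set of \(f\in H^2_R\) such that
\[
 \|f-V(0)\|_{H^2}<\delta,\qquad
 \sup_{t\ge0}\dist_{H^2}(S_tf,\mathcal T)<\delta .
\]
The next lemma plays the role of \cite[Proposition~4.2]{Chen}. It is the
standard construction of a strong stable fiber \cite{HPS}. The orbit of \(f\)
is allowed to drift along the torus.

\begin{lemma}\label{lem:fiber}
Let \(W,V',R\) be as in Proposition~\ref{prop:transfer}. For small
\(\delta'>0\) there is a map \(\mathsf h:\mathcal N(V',R,\delta')\to H^2_R\),
continuous in \(H^2\), with \(\mathsf h(V'(0))=W(0)\) and
\[
 \|S_t\mathsf h(f)-S_tf\|_{H^2}\le Ce^{-\gamma t/3}\qquad(t\ge0).
\]
The constant does not depend on \(f\).
\end{lemma}

\begin{proof}
Put \(g=S_{1/\gamma}\) and \(f_n=g^n(f)\). We seek a sequence with
\(b_{n+1}=g(f_n+b_n)-g(f_n)\) for \(n\ge n_0\), decomposed according to the
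splitting at \(f_n\). Prescribe the \(E^s\) component of \(b_{n_0}\) to be that of
\((W-V')(n_0/\gamma)\). Sum the \(E^s\) equation forward and the \(E^c\) equation
backward from infinity.

The map \(g\) is smooth near the compact set \(\mathcal T'\). For large \(n_0\) and
small \(\delta'\), the resulting equation is therefore a contraction on a small
ball for each of the norms \(\sup e^{a(n-n_0)}\|b_n\|\), with \(a=1/3\) and
\(a=1/4\). Put \(\mathsf h(f)=g^{-n_0}(f_{n_0}+b_{n_0})\). For \(f=V'(0)\),
uniqueness identifies the fixed point with \(W-V'\). Each \(f_n\) depends
continuously on \(f\), and the tail of the sequence is uniformly small in the
weaker norm. Hence the fixed point is continuous in that norm.
\end{proof}

\subsection{Choosing the datum}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(V_0\) be a solution on any axial torus, for instance \(V_0=0\). Fix an
integer \(\sigma_0\ge2\) and a small \(\delta_0>0\). We construct a smooth datum
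within \(\delta_0\) of \(V_0(0)\) in \(H^{\sigma_0}\).

By induction we choose sets \(\mathcal N_j=\mathcal N(V_j,R_j,\delta_j)\) and
continuous maps \(\mathsf H_j:\mathcal N_j\to\mathcal N_0\), with decreasing
images, such that
\begin{equation}\label{eq:history}
 \|S_t\mathsf H_j(f)-S_tf\|_{H^2}\le C_je^{-b_jt}
 \qquad(f\in\mathcal N_j,\ t\ge0)
\end{equation}
for some \(b_j>0\). Start with \(R_0=1\) and \(\mathsf H_0=\mathrm{Id}\). Put
\(u_j^0=\mathsf H_j(V_j(0))\). By Lemma~\ref{lem:reg} this datum is smooth.

Suppose that stage \(j-1\) is complete, and put \(\sigma_j=\sigma_0+j\). By
\eqref{eq:history} and Lemma~\ref{lem:reg}, the map \(\mathsf H_{j-1}\) takes
bounded sets of \(H^{\sigma_j+2}\) to bounded sets of \(H^{\sigma_j+1}\). It is
continuous in \(H^2\), and hence, by interpolation, continuous from
\(H^{\sigma_j+2}\) to \(H^{\sigma_j}\).

Apply Proposition~\ref{prop:transfer} to \(V_{j-1}\) and \(R_{j-1}\), with
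\(\sigma=\sigma_j+2\), a small \(\delta<\delta_{j-1}/2\), and a large
\(M_j\ge j\). We obtain \(W_j,V_j,R_j\), an index \(n_j\ge M_j^{1/2}\) and
\(\eps_j=M_j^{-A}\). By the continuity just proved, \(\delta\) can be chosen so
that
\begin{equation}\label{eq:cauchy}
 \|\mathsf H_{j-1}(W_j(0))-u^0_{j-1}\|_{H^{\sigma_j}}\le2^{-j}\delta_0 .
\end{equation}

Let \(\mathsf h_j\) be the map of Lemma~\ref{lem:fiber}. If \(\delta_j\) is small, it
takes \(\mathcal N_j\) into \(\mathcal N_{j-1}\). Indeed, on a long bounded interval
the orbit of \(\mathsf h_j(f)\) follows \(W_j\). After that it follows the orbit of
\(f\), which stays near the torus of \(V_j\). Put
\(\mathsf H_j=\mathsf H_{j-1}\circ\mathsf h_j\). Then \eqref{eq:history} holds at
stage \(j\), and the left side of \eqref{eq:cauchy} is
\(\|u_j^0-u_{j-1}^0\|_{H^{\sigma_j}}\).

Let \(P_0\) denote averaging in \(y\), and put \(t_j=\eps_j^{-2}\). The constants
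in \eqref{eq:history} at stage \(j-1\) were fixed before \(M_j\). Together with
Proposition~\ref{prop:transfer}(2), this gives
\(\|S_tu_j^0-V_j(t)\|_{H^2}\le\eps_j^3\) for \(t\ge t_j\). We decrease \(\delta_j\)
and compare orbits on the same two ranges of time as above. By
Proposition~\ref{prop:transfer}(3) we then have
\begin{equation}\label{eq:persist}
 \bigl|\Phi\bigl(P_0S_t\mathsf H_j(f)\bigr)_{n_j}\bigr|\ge\eps_j^2
 \qquad(f\in\mathcal N_j,\ t\ge t_j).
\end{equation}
This completes stage \(j\).

By \eqref{eq:cauchy}, the data \(u_j^0\) converge in \(C^\infty\) to a datum \(u_0\)
within \(\delta_0\) of \(V_0(0)\) in \(H^{\sigma_0}\). For \(i\ge j\) the datum
\(u_i^0\) belongs to the image of \(\mathsf H_j\). By continuous dependence at
each fixed time, \(u(t)=S_tu_0\) satisfies \eqref{eq:persist} for every \(j\).
It also has \(H^2\) norm at most one.

Take \(s_*=8A+2\). By (B4), for \(s\ge s_*\) and all \(t\ge t_j\),
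\[
 \|u(t)\|_{H^s}\ge c_s\,n_j^{\lfloor s\rfloor}\eps_j^2
 \ge c_sM_j^{(s-1)/2-2A}\ge c_sM_j^{s/4}=c_s\,t_j^{s/(8A)} .
\]
Since \(t_j\to\infty\), both assertions in \eqref{eq:main} follow, with
\(c_*=1/(9A)\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
A small constant lies on an axial torus, so the preceding proof applies near
it. For a positive integer \(m\), the map
\(u\mapsto m\,u(m^2t,mx,my)\) preserves \eqref{eq:nls} and \eqref{eq:main}. This
gives the result near every constant. A solution on \(\T^2\) is also a solution
on \(\T^d\), and a Galilean transformation takes the constant to the given
plane wave.
\end{proof}

\end{document}
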